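\documentclass[a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage{hyperref}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\bS{\mathbb S}
\def\cF{\mathcal F}
\def\cG{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\di}{\mathop{}\!\mathrm{d}}

\title[Spheres with no simple closed geodesic]{A $C^{1,\alpha}$ sphere can have no simple closed geodesic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct a Riemannian metric on the two-sphere, of class $C^{1,\alpha}$ for all $\alpha<1$ and with curvature bounded above, that has no simple closed geodesic. More precisely, the Lusternik--Schnirelmann theorem holds for all metrics of class $C^{1,\omega}$ if and only if $\int_0^1(r\omega(r))^{-1/2}\di r=\infty$. We also give a polyhedral sphere with no simple closed quasigeodesic. In both settings, three weakly simple ones always exist.
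\end{abstract}

\maketitle

\section{Introduction}

The purpose of this paper is to determine how regular a metric on the two-sphere must be for the theorem of the three geodesics to hold. We find the exact threshold. Below it, and also on non-convex polyhedra, not even one of the three curves need be simple.

Let us first fix the terminology. A \emph{modulus} is a continuous, concave, non-decreasing function $\omega\colon[0,\infty)\to[0,\infty)$ which vanishes at $0$ and nowhere else. A Riemannian metric is $C^{1,\omega}$ if, locally in smooth charts, its first derivatives have a multiple of $\omega$ as a modulus of continuity. A \emph{geodesic} of a $C^1$ metric is a non-constant solution of the geodesic equation. Every locally shortest curve of constant speed is such a solution \cite[Section 2.1]{SS}. Closed curves are parametrized by $\R/\Z$ with constant speed, and are counted up to isometries of $\R/\Z$. A closed curve is \emph{simple} if it is injective, \emph{weakly simple} if it is a uniform limit of simple closed curves, and \emph{prime} if it is not an iterate of a shorter one.

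The theorem of L.~Lusternik and L.~Schnirelmann \cite{LS} states that any smooth metric on $\bS^2$ has three simple closed geodesics. Complete proofs were given by W.~Ballmann \cite{Ballmann} and M.~Grayson \cite{Grayson}, among others; see \cite{DMMS} for the history and for reversible Finsler metrics. The statement makes sense for any $C^1$ metric. However, P.~Hartman \cite{Hartman} discovered that geodesics of a $C^{1,\alpha}$ metric can branch; see also \cite{HW}. In \cite[Section 2.5]{AKKLT}, branching is excluded under the Osgood condition $\int_0^1\di r/\omega(r)=\infty$, and is shown to occur for some moduli only slightly worse than $r\log(1/r)$. These results are local, and say nothing about the existence of closed geodesics.

There is a parallel story for \emph{polyhedral spheres}, that is, flat metrics on $\bS^2$ with finitely many conical points, called vertices. A vertex is convex or concave according to whether its total angle is smaller or larger than $2\pi$. A \emph{quasigeodesic} is a curve which is straight away from the vertices, and whose two angles are at most $\pi$ at a convex vertex and at least $\pi$ at a concave one. The notion is needed because locally shortest curves avoid convex vertices; in the same vein, a typical convex surface has no locally shortest closed curve \cite{Gruber}. A.~V.~Pogorelov \cite{Pogorelov} proved that a convex polyhedron has three simple closed quasigeodesics, if an arc run back and forth between two vertices of angle at most $\pi$ is counted as simple. J.~Chartier and A.~de Mesmay \cite{CdM}, whose definition we follow, obtained one \emph{weakly} simple closed quasigeodesic on any polyhedral sphere. They expressed the belief that simplicity has to be given up in the non-convex case.

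Two questions arise, which to our knowledge were open. For which moduli $\omega$ does the Lusternik--Schnirelmann theorem hold in the class $C^{1,\omega}$? And does every polyhedral sphere have a simple closed quasigeodesic?

\medskip

The answer to the first question is the condition
\begin{equation}\label{eq:O}\tag{O}
\int_0^1\frac{\di r}{\sqrt{r\,\omega(r)}}=\infty .
\end{equation}
If $\omega(r)=r\log^b(1/r)$ near $0$, it holds exactly when $b\le 2$. Our main result is its necessity.

\begin{theo}\label{thm:A}
If the modulus $\omega$ does not satisfy \eqref{eq:O}, there is a $C^{1,\omega}$ metric on $\bS^2$ with no simple closed geodesic. It is conformal to the round metric, and its Gauss curvature is an integrable function bounded from above.

For a suitable $\omega$, this metric is smooth outside three arcs and belongs to $W^{2,p}$ for all $p<\infty$, hence to $C^{1,\alpha}$ for all $\alpha<1$.
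\end{theo}

The same construction answers the second question negatively, which confirms the belief stated in \cite{CdM}.

\begin{theo}\label{thm:B}
There is a polyhedral sphere with nine vertices, all of total angle larger than $\pi$, which has no simple closed quasigeodesic.
\end{theo}

The condition on the angles also rules out the doubled arcs allowed by Pogorelov.

Both examples are spheres with three thin spikes. By the Gauss--Bonnet formula, a simple closed geodesic has to go over the tip of a spike, so it leaves that tip along two branches. We design the spikes so that a geodesic leaving the tip either crosses itself further on, or passes through one prescribed point. The two branches must then meet. On the polyhedron, the prescribed point is a concave vertex. In the Riemannian case it lies on a segment of very negative curvature, modelled on Hartman's examples, which captures all nearby geodesics. A capture effect of this kind, for a Lipschitz metric, is used by G.~Carron, I.~Mondello and D.~Tewodrose \cite{CMT} to violate curvature-dimension conditions.

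Our last result shows that the two examples are optimal.

\begin{theo}\label{thm:C}\leavevmode
\begin{enumerate}[i)]
\item Every $C^1$ metric on $\bS^2$ has at least three prime weakly simple closed geodesics.
\item If $\omega$ satisfies \eqref{eq:O}, every $C^{1,\omega}$ metric on $\bS^2$ has at least three simple closed geodesics.
\item Every polyhedral sphere has at least three prime weakly simple closed quasigeodesics.
\end{enumerate}
\end{theo}

Like Pogorelov, we prove this by smoothing the metric. The point is to prevent the three curves from merging in the limit.

Section \ref{sec:local} contains the local study of geodesics on both sides of the threshold \eqref{eq:O}. The two examples are built in Section \ref{sec:AB}, and Theorem \ref{thm:C} is proved in Section \ref{sec:C}.

\section{Geodesics of $C^{1,\omega}$ metrics}\label{sec:local}

Given a modulus $\omega$, we set $W(r)=\int_0^{|r|}\omega$. This function is convex, and $W'$ is locally absolutely continuous with modulus of continuity $2\omega$. By concavity of $\omega$,
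\begin{equation}\label{eq:W}
\tfrac12\, r\,\omega(r)\le W(r)\le r\,\omega(r)\qquad\text{for } r\ge0 .
\end{equation}
Hence \eqref{eq:O} is equivalent to $\int_0^1W^{-1/2}=\infty$.

\subsection{Uniqueness}
We begin with a second order form of Osgood's classical argument.

\begin{lem}\label{lem:unique}
If $\omega$ satisfies \eqref{eq:O}, a geodesic of a $C^{1,\omega}$ metric is determined by its position and velocity at one time.
\end{lem}

\begin{proof}
Let $x,y$ be two solutions in a chart with the same data at $t=0$. Set $d=|x-y|$ and $v=|x'-y'|$. For small $t$, the geodesic equation gives $|x''-y''|\le C(\omega(d)+v)$. Define $R\ge d$ by $W(R)=v^2+W(d)$. Wherever $0<R\le 1$, and with constants that may change,
\[
\omega(R)|R'|\le C\big(v\,\omega(d)+v^2\big)\le C\big(\sqrt{W(R)}\,\omega(R)+W(R)\big).
\]
By \eqref{eq:W} we have $W(R)\le R\,\omega(R)$ and $W(R)\ge\omega(1)R^2/2$. Thus $|R'|\le C\sqrt{W(R)}$. Since $R(0)=0$ and $\int_0^1W^{-1/2}=\infty$, the function $R$ vanishes near $0$.
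\end{proof}

\subsection{A cone whose axis captures geodesics}\label{sec:cone}
Fix $\beta=1/20$. Consider the flat cone of total angle $\beta$ and apex $T$, with metric
\[
g_0=\di r^2+r^2\di\theta^2=e^{2s}(\di s^2+\di\theta^2),\qquad \theta\in\R/\beta\Z,\quad s=\log r .
\]
We call $\{\theta=0,\ r\le1\}$ the \emph{axis} and $\{\theta=0,\ r\ge1\}$ the \emph{slit}. Let $P$ be their common endpoint, and let $Q$ be the point of the axis where $s=-5/2$.

Choose smooth functions $\chi,\psi\colon\R\to[0,1]$, compactly supported in $(-4,-1)$ and $(-\beta/2,\beta/2)$ respectively, with $\chi=1$ on $[-3,-2]$ and $\psi=1$ on $[-\beta/4,\beta/4]$. Regard $V=\psi W$ as a function on $\R/\beta\Z$, and for $\eta\ge0$ set
\[
g_\eta=N\,(\di s^2+\di\theta^2),\qquad N=e^{2s}\big(1+\eta\,\chi(s)V(\theta)\big).
\]
Away from $T$, this is a $C^{1,\omega}$ metric. After a change of parameter, its geodesics are the solutions of
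\begin{equation}\label{eq:newton}
s''=\tfrac12\partial_sN,\qquad \theta''=\tfrac12\eta\, e^{2s}\chi(s)V'(\theta),\qquad s'^2+\theta'^2=N .
\end{equation}
By a \emph{ray} we mean any maximal geodesic issuing radially from $T$.

\begin{prop}\label{prop:cone}
For every small enough $\eta\ge0$, the following hold.
\begin{enumerate}[i)]
\item Away from $T$, the curvature $K$ of $g_\eta$ is integrable and bounded from above, and $\int K_+\di A<\beta/3$.
\item We have $s''>0$ along all solutions of \eqref{eq:newton}. Every ray goes to infinity, and a ray that meets the slit contains the axis.
\item Assume that $\eta>0$ and that \eqref{eq:O} fails. Then there is $\delta>0$ such that every geodesic arc which joins $\{s=-3\}$ to $\{s=-2\}$ inside $\{-3\le s\le-2,\ |\theta|\le\delta\}$ passes through $Q$.
\end{enumerate}
\end{prop}

\begin{proof}
i) Write $f=\chi V$ and $\Delta=\partial_s^2+\partial_\theta^2$. Then
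\[
K\di A=-\tfrac12\Delta\log(1+\eta f)\di s\di\theta
=\left(\frac{\eta^2|\nabla f|^2}{2(1+\eta f)^2}-\frac{\eta\,\Delta f}{2(1+\eta f)}\right)\di s\di\theta .
\]
As $W''$ is non-negative and locally integrable, $\Delta f$ is integrable and bounded from below. The last density is therefore integrable and at most $C\eta$, and it is supported in $\{-4\le s\le-1\}$.

ii) For small $\eta$ we have $s''\ge e^{2s}/2$. Let a ray reach $\{s=-4\}$ at time $0$, with $\theta(0)=\theta_0\in[-\beta/2,\beta/2]$. Then $\theta'(0)=0$ and $s'(0)=e^{-4}$. Integrating $(s'^2)'\ge e^{2s}s'$, we get $s'\ge e^s/\sqrt2$ for $t\ge0$. So the ray reaches $s=\infty$ in time at most $\tau=\sqrt2\,e^4$. By \eqref{eq:newton}, if $\eta$ is small, then along the whole ray
\[
|\theta-\theta_0|\le\eta\,\tau^2\|V'\|_\infty<\beta/8 .
\]
Assume that the ray meets the slit. Then $|\theta_0|<\beta/8$, and $|\theta|<\beta/4$ at all times. In this range $V=W$, so $\theta\theta''\ge0$. Hence $\theta^2$ is convex with zero initial derivative, and is non-decreasing. It thus vanishes up to the time when the slit is met.

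iii) We may assume that $N\le1$ for $s\le-2$, and we take $\delta\le\beta/4$. Consider an arc as in the statement, parametrized as in \eqref{eq:newton} with $s(0)=-5/2$. Since $|s'|\le1$, it is defined on $[-1/2,1/2]$. Suppose that $\theta_0:=\theta(0)\neq0$. Changing the signs of $\theta$ and $t$ if necessary, we have $\theta_0>0$ and $\theta'(0)\ge0$. Then $\theta$ is increasing on $[0,1/2]$, and $\theta''\ge a\,\omega(\theta)/2$ there, where $a=\eta e^{-6}$. Multiplying by $2\theta'$ and integrating, we obtain
\[
\theta'^2\ge a\big(W(\theta)-W(\theta_0)\big)\ge a\,W(\theta-\theta_0).
\]
It follows that
\[
\frac12\le\int_0^\delta\frac{\di r}{\sqrt{a\,W(r)}}\,.
\]
As \eqref{eq:O} fails, this is false for small $\delta$. Hence $\theta_0=0$.
\end{proof}

\section{Proof of Theorems \ref{thm:A} and \ref{thm:B}}\label{sec:AB}

\subsection{A flat sphere with three spikes}
Open the flat cone of Section \ref{sec:cone} along the slit, and insert a flat wedge of angle $2\pi/3-\beta$ with apex $P$. We call the resulting surface the \emph{spike}. It is homeomorphic to a plane and has two vertices: $T$, of angle $\beta$, and $P$, of angle $8\pi/3-\beta$. Explicitly, it is obtained from the union of the planar sectors
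\[
S=\{re^{i\theta}: r\ge0,\ 0\le\theta\le\beta\},\qquad
S'=\{e^{i\beta}+re^{i\theta}: r\ge0,\ \beta\le\theta\le2\pi/3\}
\]
by gluing $[0,1]$ to $[0,e^{i\beta}]$, and $[1,\infty)$ to its image under
\[
z\mapsto e^{i\beta}+e^{2\pi i/3}(z-1).
\]
This map is a rotation of angle $2\pi/3$ about some point $O$. Fix $R$ so large that the disc $D(O,R)$ contains $D(0,2)$ and that, outside this disc, $S\cup S'$ is a fundamental domain for the rotation. Let $Y$ be the part of the spike given by $\overline{D(O,R)}$. Then $Y$ is a closed topological disc. Its complement is isometric to the part $\{r>R\}$ of a flat cone of angle $2\pi/3$.

An \emph{escaping line} is a half-line contained in the closed sector $S$ whose origin lies on the unit circle. The two lips of the slit are escaping lines. In the cone of angle $2\pi/3$, the asymptotic directions of the escaping lines fill a closed interval $I$ of length $\beta=1/20$.

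Now take the double of an equilateral triangle of large side $\Lambda$. Its vertices $v_i$, $i\in\Z/3\Z$, have angle $2\pi/3$. Replace the ball of radius $R$ about each $v_i$ by a copy $Y_i$ of $Y$. We rotate $Y_i$ so that $I$ becomes the set of directions, in one of the two faces, which make an angle $\varphi\in[1/20,1/10]$ with the side $[v_i,v_{i+1}]$. The result is a polyhedral sphere $X$ with six vertices $T_i,P_i$.

\begin{lem}\label{lem:cross}
If $\Lambda$ is large enough, every escaping line of $Y_i$, continued as a geodesic of $X$, crosses itself transversally after leaving $Y_i$ and before meeting $Y_1\cup Y_2\cup Y_3$ again.
\end{lem}

\begin{proof}
On the doubled triangle of side $1$, let $\sigma_\varphi$ be the geodesic leaving $v_i$ in the direction $\varphi\in[1/20,1/10]$. It runs in a face until it enters the ball $B(v_{i+1},1/2)$, which is a piece of a cone of angle $2\pi/3$. In suitable polar coordinates about $v_{i+1}$, its equation is $r=\sin\varphi/\cos\theta$. The two points with $\theta=\pm\pi/3$ coincide, and lie at distance $2\sin\varphi<1/2$ from $v_{i+1}$. The unit tangent vectors there have radial and angular components $(\pm\sqrt3/2,1/2)$. So $\sigma_\varphi$ crosses itself transversally before it meets a vertex.

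Suppose that the lemma fails for a sequence $\Lambda_k\to\infty$ and a sequence of escaping lines. Each of them leaves $Y_i$ along a line at distance at most $R$ from $v_i$, with asymptotic direction in $[1/20,1/10]$. After rescaling by $1/\Lambda_k$, the three discs shrink to the vertices, and a subsequence of these geodesics converges to some $\sigma_\varphi$, in $C^1$ away from $v_i$. Transversal crossings persist under $C^1$ perturbation, so we get a contradiction.
\end{proof}

From now on such a $\Lambda$ is fixed.

\subsection{The two examples}
Both examples depend on a small radius $\rho>0$.

\smallskip
\emph{The Riemannian sphere $M_\rho$.} Assume that \eqref{eq:O} fails, and fix $\eta>0$ as in Proposition \ref{prop:cone}. On the disc $\{r<1\}$ about each $T_i$, replace $g_0$ by $g_\eta$. Then smooth the six vertices as follows. Near a vertex of angle $\vartheta$, the metric is a constant multiple of $e^{2b\log|z|}|\di z|^2$ in a conformal coordinate $z$, where $b=\vartheta/2\pi-1$. We replace $\log|z|$ by its convolution with a smooth radial probability density, supported in the ball of radius $\rho/2$ about the vertex. By the mean value property, the metric is unchanged outside that ball. Inside, it becomes smooth, and its curvature has constant sign and integral $2\pi-\vartheta$.

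All these changes are conformal. Hence $M_\rho$ is a $C^{1,\omega}$ conformal metric on a Riemann sphere, and its curvature is integrable and bounded from above.

\smallskip
\emph{The polyhedral sphere $\Pi_\rho$.} Here $\eta=0$, and we leave the vertices $P_i$ untouched. The ball $B(T_i,\rho)$ is the double of a circular sector of angle $\beta/2$. Cut off the tip of this sector along the segment perpendicular to its bisector at distance $\rho/2$, and double what remains. This replaces $T_i$ by two vertices of angle $\pi+\beta/2$. So $\Pi_\rho$ has nine vertices, all of angle larger than $\pi$.

\smallskip
In both cases, we call \emph{caps} the three open discs that replace the balls $B(T_i,\rho)$. Each cap has non-negative curvature, of total mass $2\pi-\beta$. In the rest of this section, ``geodesic'' means quasigeodesic when we speak of $\Pi_\rho$.

\subsection{Simple closed geodesics have to follow an axis twice}

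\begin{lem}\label{lem:GB}
A simple closed geodesic of $M_\rho$ or $\Pi_\rho$ meets a cap, and is not contained in it.
\end{lem}

\begin{proof}
Let $D$ be a closed disc bounded by the geodesic $\gamma$. We claim that the positive part of the curvature measure gives $D$ a mass at least $2\pi$.

On $M_\rho$, this follows from the Gauss--Bonnet formula $\int_DK\di A=2\pi$. The formula is valid here because the metric is $e^{2u}$ times a smooth one, with $u\in C^1$ and $\Delta u\in L^1$, and $\gamma$ is $C^2$. Indeed, Green's formula $\int_D\Delta u=\int_\gamma\partial_\nu u$ then holds by mollification.

On $\Pi_\rho$, the Gauss--Bonnet formula writes $2\pi$ as the sum of the curvatures of the interior vertices and of the numbers $\pi-\phi$, where $\phi$ runs over the angles of $D$ at the vertices on $\gamma$. At a concave vertex, $\pi-\phi\le0$. At a convex vertex of total angle $\vartheta$ we have $\vartheta-\phi\le\pi$, that is, $\pi-\phi\le2\pi-\vartheta$. This proves the claim.

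If $\gamma$ were contained in a cap, it would bound a disc of mass at most $2\pi-\beta$. If it avoided the three caps, one of the two discs it bounds would meet at most one of them. By Proposition \ref{prop:cone} i), the positive curvature of this disc would be less than $(2\pi-\beta)+\beta$. Both cases contradict the claim.
\end{proof}

Let $\gamma$ be a simple closed geodesic, viewed as a periodic curve of unit speed, and let $(t_-,t_+)$ be a maximal time interval that it spends in a cap. We call
\[
\gamma^+(t)=\gamma(t_++t),\qquad\gamma^-(t)=\gamma(t_--t),\qquad t\ge0,
\]
its two \emph{branches}. Each starts on the circle $\{r=\rho\}$ as a straight line moving outwards. By Proposition \ref{prop:cone} ii), the derivative of $r$ along it remains positive at least until $r=1/2$.

\begin{lem}\label{lem:axis}
Let $\rho_k\to0$, and let $\gamma_k$ be simple closed geodesics of $M_{\rho_k}$ (respectively, of $\Pi_{\rho_k}$). Along a subsequence, the first passages of both branches $\gamma_k^\pm$ through the annulus $A=\{e^{-4}\le r\le1/2\}$ converge in $C^1$ to the part of the axis lying in $A$.
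\end{lem}

\begin{proof}
We may assume that the cap is in the same spike for all $k$. A branch reaches $A$ along a line at distance at most $\rho_k$ from the apex, so its direction on entering $A$ tends to the radial one. The right-hand sides in \eqref{eq:newton} are continuous and do not depend on $k$. By the Arzel\`a--Ascoli theorem, a subsequence of the passages converges in $C^1$ to a piece of a ray $\sigma$ of $g_\eta$.

Suppose that $\sigma$ does not contain the axis. By Proposition \ref{prop:cone} ii), it goes to infinity without meeting the slit, so its part in $\{r\ge1\}$ is an escaping line. By Lemma \ref{lem:cross}, its continuation in $X$ crosses itself transversally. From $\{r=1/2\}$ up to this crossing, it stays in the flat region and at a positive distance from the vertices. For large $k$ the branch follows it in $C^1$, and therefore has a transversal self-crossing too. This is impossible, since $\gamma_k$ is simple.
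\end{proof}

\subsection{The Riemannian example has no simple closed geodesic}

\begin{proof}[Proof of Theorem \ref{thm:A}]
We show that $M_\rho$ has no simple closed geodesic when $\rho$ is small. Otherwise there is a sequence $\gamma_k$ as in Lemma \ref{lem:axis}. Let $\delta$ be given by Proposition \ref{prop:cone} iii); it does not depend on $k$. For large $k$, both branches cross $\{-3\le s\le-2\}$ inside $\{|\theta|\le\delta\}$, so both pass through $Q$. Thus $\gamma_k$ goes through $Q$ once with $\di r(\gamma_k')>0$ and once with $\di r(\gamma_k')<0$. It is not simple, a contradiction.

For the last assertion, take $\omega(r)=r\log^3(1/r)$ on $[0,e^{-3}]$, extended by a constant. This is a modulus for which \eqref{eq:O} fails. Since $\beta/2<e^{-3}$, the function $V$ is smooth away from $0$, and $|V''(\theta)|\le C\log^3(1/|\theta|)$. So the metric is smooth outside the three axes, and it is in $W^{2,p}$ for all $p<\infty$.
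\end{proof}

\subsection{The polyhedral example has no simple closed quasigeodesic}

\begin{proof}[Proof of Theorem \ref{thm:B}]
We show that $\Pi_\rho$ works when $\rho$ is small. Otherwise there is a sequence $\gamma_k$ as in Lemma \ref{lem:axis}. Being straight, both branches approach $P$ along segments which converge to the axis.

Suppose that, for infinitely many $k$, one of the branches misses $P$ on this approach. In a fixed conical neighbourhood of $P$, it is a line whose distance to the apex is positive and tends to $0$. The angle that it sweeps, seen from $P$, tends to $\pi$. The only two directions at $P$ which make an angle $\pi$ with the axis on one side are those of the lips of the slit. Hence, after passing $P$, a subsequence of the branches converges in $C^1$ to one of the lips. This is an escaping line, so Lemma \ref{lem:cross} shows again that $\gamma_k$ crosses itself for large $k$, which is impossible.

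Therefore both branches hit $P$ for large $k$. As $\gamma_k$ is simple, it passes through $P$ only once, so it arrives along one branch and leaves along the other. One of its two angles at $P$ then tends to $0$. But $P$ is concave, so both angles are at least $\pi$. This is a contradiction.
\end{proof}

\section{Proof of Theorem \ref{thm:C}}\label{sec:C}

\subsection{Three limit curves for a sequence of smooth metrics}
We use the curve shortening flow, which moves a curve with normal velocity equal to its geodesic curvature $\kappa$. The following statement is due to Grayson \cite{Grayson}; see \cite[Theorem 2.1]{DMMS} for this formulation.

\begin{thm}\label{thm:CSF}
On a smooth Riemannian sphere, every smooth embedded circle $c$ has a unique maximal evolution $c(t)$, $0\le t<t_c$, by smooth embedded circles. The set of pairs $(t,c)$ with $t<t_c$ is open, and $c(t)$ depends continuously on $(t,c)$ in the smooth topology. The length satisfies $L'=-\int\kappa^2$, and it tends to $0$ as $t\to t_c$ if $t_c<\infty$.
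\end{thm}

Let $h$ be the round metric, and let $(g_j)$ be smooth metrics on $\bS^2$ such that
\begin{equation}\label{eq:bilip}
C^{-1}h\le g_j\le Ch
\end{equation}
for some constant $C$. A sequence $(c_k)$ of smooth embedded circles is \emph{almost geodesic} if there are indices $j_k\to\infty$ such that, for the metrics $g_{j_k}$, the lengths of $c_k$ converge to some $\ell\in(0,\infty)$ and $\int_{c_k}\kappa^2\to0$. By \eqref{eq:bilip}, such a sequence has a subsequence converging uniformly to a Lipschitz loop $\gamma$. We let $\cG$ be the set of all pairs $(\gamma,\ell)$ obtained in this way, where $\gamma$ is taken up to isometries of $\R/\Z$.

\begin{prop}\label{prop:three}
The set $\cG$ has at least three elements.
\end{prop}

The proof is a variant of the classical argument of Lusternik and Schnirelmann, and uses the same family of round circles. We follow the enclosed regions in $L^1$ instead of the curves, so that no curvature bound on $g_j$ is needed.

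\begin{proof}
Assume that $\cG$ has at most two elements. Let $\ell_i$, $1\le i\le m$, be the corresponding lengths, where $m\le2$.

\textbf{Step 1.} We list the possible limits of the enclosed regions.

Sets are taken up to null sets, and the distance between two of them is the $h$-area of their symmetric difference. Let $(\gamma,\ell)\in\cG$. The image of $\gamma$ is a compact null set. Say that two points $x,y$ outside it are equivalent if $\gamma$ is zero in $H_1(\bS^2\setminus\{x,y\};\Z/2\Z)$. This splits the complement of $\gamma$ into two open classes, one of which may be empty. Let $\cF$ be the finite family made of all these classes, together with $\emptyset$ and $\bS^2$. It is stable under taking complements.

If an embedded circle $c$ is uniformly close to $\gamma$, it is homotopic to $\gamma$ within a small neighbourhood of the image of $\gamma$. Outside this neighbourhood, the two discs bounded by $c$ agree with the two classes. So each of these discs is close to an element of $\cF$.

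\textbf{Step 2.} We choose the constants.

Fix $\eps>0$ such that distinct elements of $\cF$ are at distance larger than $4\eps$. By \eqref{eq:bilip}, there is $L_0$ bounding the $g_j$-lengths of all round circles, for all $j$. There is also $\delta>0$, with $2\delta<\ell_i$ for all $i$, such that a disc whose boundary has $g_j$-length less than $\delta$ is within $\eps$ of $\emptyset$ or $\bS^2$.

Consider embedded circles whose $g_j$-length $L$ lies in $[\delta,L_0]$. By Step 1 and the definition of $\cG$, there is $\sigma>0$ such that for all large $j$,
\begin{equation}\label{eq:region}
\textstyle\int\kappa^2\le\sigma\quad\Longrightarrow\quad\text{both enclosed discs are within $\eps$ of $\cF$.}
\end{equation}
Indeed, a sequence of counterexamples would have an almost geodesic subsequence. Choose $\mu\in(0,\delta)$ with $2\mu\le\sigma$ and $C\sqrt{2\mu L_0}\le\eps$. For the same reason, there is $\sigma'>0$ such that for all large $j$,
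\begin{equation}\label{eq:length}
\textstyle\int\kappa^2\le\sigma'\quad\Longrightarrow\quad|L-\ell_i|<\mu\ \text{ for some } i .
\end{equation}
We fix one $j$ for which both implications hold, and we work with $g_j$.

\textbf{Step 3.} We cover $\bS^3$ by $m+1$ symmetric open sets.

For $p=(v,a)\in\bS^3\subset\R^3\times\R$, let $D_p=\{x\in\bS^2:\langle x,v\rangle<a\}$. This set depends continuously on $p$, and $D_{-p}$ is its complement. If $|a|\ge|v|$, it equals $\emptyset$ or $\bS^2$. Otherwise it is bounded by a round circle. We then let this circle flow, and we denote by $D_p(t)$ the evolving disc and by $L_p(t)$ the length of its boundary.

Let $U_0$ be the set of $p$ such that either $|a|\ge|v|$, or $L_p(t)<\delta$ for some $t$. For $i\ge1$, let $U_i$ be the set of $p$ for which there is $t\ge0$ such that
\begin{equation}\label{eq:window}
L_p \text{ is defined and satisfies } |L_p-\ell_i|<\mu \text{ on } [t,t+1].
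\end{equation}
These sets are invariant under $p\mapsto-p$. They are open by Theorem \ref{thm:CSF}, and because the circles are short near $\{|a|=|v|\}$.

If $p\notin U_0$, the flow exists for all time, with $\delta\le L_p\le L_0$ and $\int_0^\infty\!\int\kappa^2<\infty$. By \eqref{eq:length}, there is $i$ such that $|L_p(t)-\ell_i|<\mu$ for arbitrarily large $t$. Since $L_p$ is monotone, $p\in U_i$. So the sets $U_0,\dots,U_m$ cover $\bS^3$.

\textbf{Step 4.} We build locally constant maps $F_i\colon U_i\to\cF$ such that $F_i(-p)$ is the complement of $F_i(p)$.

Let $i\ge1$, and let $(p,t)$ satisfy \eqref{eq:window}. Then $\int_t^{t+1}\!\int\kappa^2<2\mu\le\sigma$. By \eqref{eq:region}, the disc $D_p(t')$ is within $\eps$ of $\cF$ for some $t'\in[t,t+1]$. The $h$-area swept by the curve during $[t,t+1]$ is at most
\[
C\int_t^{t+1}\!\!\int|\kappa|\le C\sqrt{2\mu L_0}\le\eps .
\]
Hence $D_p(t)$ is within $2\eps$ of an element of $\cF$. This element is unique, and it is locally constant in $(p,t)$. For a given $p$, the times $t$ satisfying \eqref{eq:window} form an interval, because $L_p$ is monotone. So the element depends only on $p$, and we call it $F_i(p)$.

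For $i=0$, we set $F_0(p)=D_p$ if $|a|\ge|v|$. Otherwise, the times when $L_p(t)<\delta$ form an interval. During this interval $D_p(t)$ stays within $\eps$ of one of the sets $\emptyset$ and $\bS^2$, which we call $F_0(p)$. This map is locally constant as well.

\textbf{Step 5.} We obtain a contradiction.

Choose a map $e\colon\cF\to\{\pm1\}$ which takes opposite values on complementary sets. Choose also a partition of unity $(\phi_i)$ subordinate to $(U_i)$, made of even functions. Then
\[
p\longmapsto\big(\phi_i(p)\,e(F_i(p))\big)_{0\le i\le m}
\]
is a continuous odd map from $\bS^3$ to $\R^{m+1}\setminus\{0\}$. As $m+1\le3$, this contradicts the Borsuk--Ulam theorem.
\end{proof}

It remains to identify the elements of $\cG$ in our two settings.

\subsection{Metrics of class $C^1$}

\begin{proof}[Proof of Theorem \ref{thm:C} i) and ii)]
Let $g$ be a $C^1$ metric, and let $g_j$ be smooth metrics converging to $g$ in $C^1$. Let $(\gamma,\ell)\in\cG$ be the limit of an almost geodesic sequence $(c_k)$. In charts, and with the arclength parameter, we have
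\[
c_k''+\Gamma_{g_{j_k}}(c_k',c_k')=\kappa\nu,
\]
where $\nu$ is a unit normal. The right-hand side tends to $0$ in $L^2$, and the Christoffel symbols converge uniformly. So the velocities are equicontinuous, $c_k\to\gamma$ in $C^1$, and $\gamma$ is a weakly simple closed geodesic of $g$ of length $\ell$.

Suppose that $\gamma\colon\R/\Z\to\bS^2$ has period $1/n$ with $n\ge2$, and take $k$ large. For each $t$, consider the $n$ short arcs of $c_k$ around the times $t+i/n$, $i\in\Z/n\Z$. They are disjoint and $C^1$ close to the same oriented arc of $\gamma$, so they are ordered from left to right. This gives a linear order on $\Z/n\Z$ which is locally constant in $t$, hence constant. But replacing $t$ by $t+1/n$ permutes the arcs cyclically, and a non-trivial permutation preserves no linear order on a finite set. So $\gamma$ is prime, and i) follows from Proposition \ref{prop:three}.

Assume now that $g$ is $C^{1,\omega}$ and that \eqref{eq:O} holds. Let $\gamma(t_1)=\gamma(t_2)$. A $C^1$ limit of simple curves has no transversal crossing, so $\gamma'(t_1)=\pm\gamma'(t_2)$. If the sign is negative, Lemma \ref{lem:unique} gives $\gamma(t_1+t)=\gamma(t_2-t)$ for all $t$. Then $\gamma'$ vanishes at $(t_1+t_2)/2$, which is absurd. If the sign is positive, the same lemma shows that $t_2-t_1$ is a period, so it is an integer. Thus $\gamma$ is simple, which proves ii).
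\end{proof}

\subsection{Polyhedral spheres}

\begin{proof}[Proof of Theorem \ref{thm:C} iii)]
Near a vertex of angle $2\pi b$, the metric is $\di r^2+b^2r^2\di\varphi^2$ for $r<r_0$, where $\varphi\in\R/2\pi\Z$. We use $re^{i\varphi}$ as a smooth chart. Choose a smooth monotone function $a$ equal to $b$ near $0$ and to $1$ on $[1,\infty)$, and set $a_j(r)=a(jr)$. For large $j$, define
\[
g_j=a_j(r)^2\di r^2+b^2r^2\di\varphi^2
\]
near each vertex, leaving the metric unchanged elsewhere. These metrics are smooth and satisfy \eqref{eq:bilip}. Near the vertex, the curvature is $a_j'/(ra_j^3)$. It has the sign of $1-b$, and its integral is $2\pi(1-b)<2\pi$. Let $(\gamma,\ell)\in\cG$ be the limit of an almost geodesic sequence $(c_k)$.

\textbf{Step 1.} We show that $\gamma$ is a broken line of length $\ell$.

Use the arclength parameter on $c_k$. Away from the vertices the convergence is $C^1$ as before, and $\gamma$ is straight with unit speed. Near a vertex, the function $f_j(r)=\int_0^ru\,a_j(u)\di u$ satisfies $|\nabla f_j|=r$ and $\nabla^2f_j=g_j/a_j$. Hence
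\[
(f_{j_k}\circ c_k)''\ge\min(1,1/b)-r_0|\kappa| .
\]
As $f_j\to r^2/2$ uniformly, the function $r^2\circ\gamma$ is strictly convex as long as $r<r_0$. So $\gamma$ meets the vertices at finitely many times only.

\textbf{Step 2.} We show that $\gamma$ is a quasigeodesic.

Consider one passage of $\gamma$ through a vertex, and let $B$ be a small fixed ball about this vertex. For large $k$, the corresponding arc of $c_k$ cuts $B$ into two pieces, and meets $\partial B$ at angles tending to $\pi/2$. Let $E$ be one of the pieces, and let $\phi$ be the angle subtended at the vertex by $E\cap\partial B$. The Gauss--Bonnet formula gives
\begin{equation}\label{eq:piece}
\int_EK\di A=\pi-\phi+o(1).
\end{equation}
Along a subsequence, the two values of $\phi$ converge to the two angles of $\gamma$. These are therefore at most $\pi$ at a convex vertex, and at least $\pi$ at a concave one.

\textbf{Step 3.} We show that $\gamma$ is prime.

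Suppose that $\gamma$ is an $n$-fold iterate with $n\ge2$. Away from the vertices, the $n$ strands of $c_k$ are ordered from left to right as in the previous proof. To reach the same contradiction, it suffices to check that two strands keep their order when they go through a ball $B$ as above. If $\gamma$ enters and leaves $B$ at different points, this holds because the two arcs are disjoint.

Assume that $\gamma$ enters and leaves $B$ at the same point. Each of the two arcs then cuts off a piece with $\phi\to0$, whose total curvature tends to $\pi$ by \eqref{eq:piece}. So the vertex is convex. The two pieces cannot be disjoint, since the total curvature of $B$ is a constant smaller than $2\pi$. They are thus nested. The inner strand then lies on the same side of the outer one on entering and on leaving $B$, and the order is kept.

Every element of $\cG$ is therefore a prime weakly simple closed quasigeodesic, together with its length. Proposition \ref{prop:three} concludes the proof.
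\end{proof}

\end{document}
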